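\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt}

\newcommand{\db}{\bar\partial}
\newcommand{\hess}{i\partial\bar\partial}
\newcommand{\hX}{\widehat X}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\PC}{\textup{(PC)}}
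\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\MA}{MA}

\title[$L^2$-nonvanishing and Koll\'ar's inequality]{An $L^2$-nonvanishing theorem and the equality case of Koll\'ar's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact aspherical K\"ahler $n$-fold. We prove that $\chi(X,K_X)>0$ if and only if the universal cover of $X$ has nonzero $L^2$-cohomology in some degree, if and only if it carries a nonzero $L^2$ holomorphic $n$-form. Nothing is assumed about the curvature or the fundamental group. Thus $\chi(X,K_X)=0$ forces the vanishing of the topological Euler characteristic, the signature and the homology growth over every field. We also prove that $\chi(X,K_X)>0$ when $\pi_1(X)$ is acylindrically hyperbolic. The proof turns a twisted Bergman kernel into a random walk on the fundamental group, and traps this walk by pluripotential theory.
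\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main theorems}
Koll\'ar conjectured that $\chi(X,K_X)\geq0$ for every smooth projective variety with generically large fundamental group \cite[Conjecture 18.12.1]{Kol95}. Green and Lazarsfeld had proved this for varieties of maximal Albanese dimension \cite{GL87}, and Deng and Wang proved it for linear fundamental groups \cite{DW24}. The geometric consequences come from the \emph{strict} inequality. In \cite{DW24} it yields $L^2$ holomorphic $n$-forms on the universal cover $\tX$, whose Poincar\'e series show that $X$ is of general type. This leads to the following question.

\begin{question}\label{q:main}
When is Koll\'ar's inequality strict? When does $\tX$ carry a nonzero $L^2$ holomorphic $n$-form?
\end{question}

Koll\'ar expected strictness for varieties of general type and maximal Albanese dimension, but Ein and Lazarsfeld found a counterexample \cite{EL97}. Gromov proved strictness for K\"ahler hyperbolic manifolds \cite{Gro91}, hence for aspherical K\"ahler manifolds with word hyperbolic fundamental group.

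We show that for aspherical K\"ahler manifolds the answer to Question~\ref{q:main} depends only on the fundamental group. The obstruction is the following property.

\begin{definition}\label{def:PC}
A countable group $\Gamma$ has \emph{polynomial concentration}, or \emph{property} \PC, if there are symmetric probability measures $\mu_i$ on $\Gamma$, finite sets $W_i\subset\Gamma$, real numbers $N_i\to\infty$ and a constant $d$ such that
\begin{enumerate}
\item $\mu_i(\gamma)\leq 1/N_i$ for all $\gamma\in\Gamma$, and $|W_i|\leq N_i^{d}$;
\item for every $m\geq1$ and all $s_0,\dots,s_m\in\Gamma$,
\[
\lim_{i\to\infty}\,(\delta_{s_0}*\mu_i*\delta_{s_1}*\cdots*\mu_i*\delta_{s_m})(W_i)=1 .
\]
\end{enumerate}
\end{definition}

The basic example is a group $\Gamma=\{\gamma_1,\gamma_2,\dots\}$ with a normal subgroup $\bZ^k$, $k\geq1$. One takes $\mu_i$ uniform on the box $[-i,i]^k$ and $W_i=[-i^2,i^2]^k\cdot\{\gamma_1,\dots,\gamma_i\}$.

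\begin{thmx}\label{main:A}
Let $X$ be a compact aspherical K\"ahler manifold of dimension $n\geq1$. Then $\chi(X,K_X)\geq0$, and the following conditions are equivalent.
\begin{enumerate}
\item $\chi(X,K_X)>0$.
\item There is a nonzero $L^2$ holomorphic $n$-form on $\tX$.
\item Some $L^2$-Betti number of $\tX$ is nonzero.
\item $\pi_1(X)$ does not have property \PC.
\end{enumerate}
These conditions hold if $\pi_1(X)$ is acylindrically hyperbolic. They also hold if $\chi(X,\Omega_X^p)\neq0$ for some $p$, and in particular if the topological Euler characteristic or the signature of $X$ is nonzero.

If they fail, then for every field $\bF$, every $j$, and every tower of finite Galois covers $X_l\to X$ with $\bigcap_l\pi_1(X_l)=\{1\}$, one has
\[
\lim_{l\to\infty}\frac{\dim_\bF H_j(X_l,\bF)}{\deg(X_l/X)}=0 .
\]
\end{thmx}

The main implication is (iii)$\Rightarrow$(i). It says that one nonzero $L^2$ harmonic form, of any degree and Hodge type, forces the existence of $L^2$ holomorphic forms of top degree.

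Acylindrically hyperbolic groups include all non-elementary hyperbolic and relatively hyperbolic groups \cite{Osi16}. For these groups Theorem~\ref{main:A} produces $L^2$-cohomology without assuming any. The manifolds concerned need not be K\"ahler hyperbolic: the aspherical toroidal compactifications of \cite{HS96} contain complex tori.

Theorem~\ref{main:A} is deduced from a result in which $X$ need not be aspherical. A K\"ahler form is called \emph{aspherical} if it becomes exact on the universal cover; see \cite{DDJ26} for examples. Every K\"ahler form on an aspherical manifold is aspherical.

\begin{thmx}\label{main:B}
Let $f:X\to Y$ be a holomorphic map of compact K\"ahler manifolds which is generically finite onto its image, with $n=\dim X\geq1$. Assume that $Y$ has an aspherical K\"ahler form. Let $\Gamma=f_*\pi_1(X)\subset\pi_1(Y)$, and let $\hX\to X$ be the associated Galois cover with group $\Gamma$.
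\begin{enumerate}
\item One has $\chi(X,K_X)\geq0$. If equality holds, then $\Gamma$ has property \PC.
\item If $\Gamma$ has a nonzero $L^2$-Betti number or is acylindrically hyperbolic, then $\chi(X,K_X)>0$, and $\hX$ carries a nonzero $L^2$ holomorphic $n$-form.
\end{enumerate}
\end{thmx}

This applies to a resolution of any positive-dimensional subvariety of a compact aspherical K\"ahler manifold. In the example of Ein and Lazarsfeld, $Y$ is an abelian threefold and $\Gamma\simeq\bZ^6$.

Three things are not proved here. We do not treat generically large fundamental groups in the absence of an aspherical K\"ahler form. We do not decide whether every aspherical variety of general type satisfies the conditions of Theorem~\ref{main:A}. Finally, we neither prove nor use the Singer conjecture. Whenever it holds for $X$, the conditions of Theorem~\ref{main:A} are also equivalent to the strict Hopf inequality $(-1)^n\chi_{\rm top}(X)>0$.

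\subsection{Some history and comparison with earlier work}
Gromov's nonvanishing theorem has two ingredients. One is an index theorem for line bundles on $\tX$ whose curvature is a small real multiple of the K\"ahler form. The other is a spectral gap, which comes from a bounded primitive of that form. The extensions in \cite{Eys99a,BDET24} also use bounded primitives. Cao--Xavier \cite{CX01} and Jost--Zuo \cite{JZ00} allow primitives of linear growth, and so do Deng and Wang. The gap is then lost, and only the vanishing part of Gromov's theorem remains. Bei asked when the Euler characteristic of such a K\"ahler parabolic manifold is zero \cite{Bei17}. Li observed that on these manifolds $\chi_{\rm top}(X)=0$ implies $\chi(X,\Omega^p_X)=0$ for all $p$ \cite{Li22}. Theorem~\ref{main:A} goes in the opposite direction, from $\chi(X,K_X)$ to the topology.

When $Y$ is a torus, much more is known about the equality $\chi(X,K_X)=0$, through generic vanishing theory \cite{EL97,CDJ14,PPS17}. That theory depends on the dual torus, and it served us only as a guide.

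We keep Gromov's index theorem and combine it with Kodaira vanishing, as Eyssidieux does in \cite{Eys99b}. The inequality $\chi(X,K_X)\geq0$ follows at once, and we do not claim it as new. What is new is the substitute for the spectral gap. If $\chi(X,K_X)=0$, the twisted Bergman kernels define random walks on $\Gamma$ with very small atoms, and we show that these walks cannot spread. No holomorphic convexity is needed, which matters because it can fail for large fundamental groups \cite{OAI26}.

Several of the tools have familiar sources. The logarithmic weight in Section~\ref{sec:local} is that of Donnelly and Fefferman \cite{DF83}. The comparison of Bergman kernels with sublevel sets was suggested by \cite{Blo14,BL16}. The volume count in Section~\ref{sec:envelope} is modelled on the envelopes of Ross and Witt Nystr\"om \cite{RWN17}. Bounding $L^2$-Betti numbers by sparse equivariant complexes is an idea of Gromov and Gaboriau \cite{Gab02}, developed in \cite{Sau09,LLMSU25}.

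\subsection{Notation and conventions}
\begin{itemize}
\item Manifolds are connected, and $L^2$-(co)homology is reduced. A form and its pullback to a cover have the same name.
\item For a smooth closed real $(1,1)$-form $\theta$, a function $w$ is \emph{$\theta$-psh} if its sum with each local potential of $\theta$ is plurisubharmonic.
\item For a measure $\rho$ on $\Gamma$ we put $\check\rho(\gamma)=\rho(\gamma^{-1})$, and $\rho$ is \emph{symmetric} if $\check\rho=\rho$. The convolution $\rho*\rho'$ is the law of $gg'$ for independent $g,g'$ with laws $\rho,\rho'$.
\item The letters $c,C$ denote positive constants which may change from line to line. They never depend on the parameters $t$ and $\tau$.
\end{itemize}

\section{A localization theorem for twisted Bergman kernels}\label{sec:local}

In this section and the next we work in the setting of Theorem~\ref{main:B}. Let $\omega$ be an aspherical K\"ahler form on $Y$, and write $\omega=d\beta$ on $\tY$ with $\beta$ real. The form $\theta=f^*\omega$ is semipositive, and positive on a nonempty open set. The lift $\hat f:\hX\to\tY$ is $\Gamma$-equivariant and proper. Since $\int_X\theta^n>0$ and $\theta$ is exact on $\hX$, the group $\Gamma$ is infinite.

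Norms and volumes on $\hX$ refer to a fixed K\"ahler metric pulled back from $X$. We fix a relatively compact Borel fundamental domain $D\subset\hX$ and a relatively compact connected open set $U\supset\overline D$.

For $t\geq0$, let $L_t$ be the trivial smooth Hermitian line bundle on $\hX$ with connection $d-it\hat f^*\beta$. Its curvature satisfies $i\Theta(L_t)=t\theta$, so it is a holomorphic line bundle. For $\gamma\in\Gamma$ the form $\gamma^*\beta-\beta$ is exact on $\tY$. Hence $\gamma$ lifts to a holomorphic isometry of $L_t$, unique up to a scalar.

Let $H_t$ be the Hilbert space of $L^2$ holomorphic sections of $K_{\hX}\otimes L_t$. Let $k_t(x,y)$ be its reproducing kernel, and put
\[
B_t(y)=|k_t(y,y)|=\sup\{|s(y)|^2 : s\in H_t,\ \|s\|\leq1\}.
\]
The function $|k_t|$ is symmetric and invariant under the diagonal action of $\Gamma$. Moreover
\begin{equation}\label{eq:kernel}
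\int_{\hX}|k_t(x,y)|^2\,dx=B_t(y),\qquad |k_t(x,y)|^2\leq B_t(x)B_t(y).
\end{equation}
Consider the polynomial
\[
P(t)=\int_X{\rm td}(X)\,{\rm ch}(K_X)\exp\big(t[\theta]/2\pi\big).
\]
It has degree exactly $n$, and $P(0)=\chi(X,K_X)$.

\begin{lemma}\label{lem:index}
For $t>0$ one has $\int_DB_t=P(t)$. Consequently $\chi(X,K_X)\geq0$, and $P(t)\geq ct^n$ for small $t>0$. If $\chi(X,K_X)>0$, then $H_0\neq0$.
\end{lemma}

\begin{proof}
Let $h^q(t)$ be the integral over $D$ of the pointwise trace of the projection onto $L^2$ harmonic $L_t$-valued $(n,q)$-forms. Gromov's version of Atiyah's index theorem states that $\sum_q(-1)^qh^q(t)=P(t)$; see \cite[\S2.3]{Gro91} and \cite[Chapter 8]{Bal06}.

Let $u$ be such a harmonic form with $q\geq1$. Since $\hX$ is complete, the Bochner--Kodaira--Nakano inequality gives $\int\langle[t\theta,\Lambda]u,u\rangle\leq0$. The integrand is nonnegative, so $u$ vanishes where $\theta>0$. By unique continuation $u=0$. Thus $P(t)=h^0(t)=\int_DB_t\geq0$ for $t>0$. In particular the lowest nonzero coefficient of $P$ is positive, which gives the second assertion.

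Suppose that $P(0)>0$. For small $t>0$ there are then $y_t\in D$ and $s_t\in H_t$ with $\|s_t\|=1$ and $|s_t(y_t)|\geq c$. As an ordinary $(n,0)$-form, $s_t$ satisfies $\db s_t=it(\hat f^*\beta)^{0,1}\wedge s_t$. By elliptic estimates, a subsequence converges in $C^\infty_{\rm loc}$ as $t\to0$. The limit is a nonzero holomorphic $n$-form of norm at most $1$.
\end{proof}

For small $t>0$ we define
\begin{equation}\label{eq:mu}
\mu_t(\gamma)=\frac1{P(t)}\int_{D}\Big(\int_{\gamma D}|k_t(x,y)|^2\,dx\Big)dy\qquad(\gamma\in\Gamma).
\end{equation}
By \eqref{eq:kernel} and Lemma~\ref{lem:index}, $\mu_t$ is a probability measure on $\Gamma$, and
\begin{equation}\label{eq:atom}
\mu_t(\gamma)\leq P(t)\quad\text{for all }\gamma\in\Gamma .
\end{equation}
It is symmetric because $|k_t|$ is symmetric and invariant. We test it against the following functions.

\begin{definition}
Let $0<\tau\leq1$. A function $\zeta\geq0$ on $\hX$ is \emph{$\tau$-admissible} if it is bounded, has compact support, and $-\zeta$ is $\tau\theta$-psh. Its \emph{depth} at $\gamma\in\Gamma$ is
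\[
a_\zeta(\gamma)=\inf_{\gamma U}\zeta .
\]
\end{definition}

If $\zeta$ is $\tau$-admissible, then so is $\zeta\circ\gamma$, and $a_{\zeta\circ\gamma}(g)=a_\zeta(\gamma g)$.

\begin{lemma}\label{lem:local}
Let $0\leq t\leq1$, let $\zeta$ be $\tau$-admissible, and let $\gamma\in\Gamma$. The constants below are independent of $t,\tau,\zeta,\gamma$.
\begin{enumerate}
\item Every holomorphic section $s$ of $K_{\hX}\otimes L_t$ on $\gamma U$ satisfies $\sup_{\gamma D}|s|^2\leq C\int_{\gamma U}|s|^2$.
\item For each compact set $E\subset\hX$, one has $\int_{\gamma E}\zeta\leq C_E\,(a_\zeta(\gamma)+\tau)$.
\item For each $g\in\Gamma$, one has $a_\zeta(\gamma g)\geq c_g\,a_\zeta(\gamma)-\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii) we may assume that $\gamma=1$. If $\phi$ is a local potential of $\theta$, then $L_t$ has a local holomorphic frame of squared norm $\exp(-t\phi)$. So (i) follows from the mean value inequality. The function $\zeta\geq0$ satisfies $\Delta\zeta\leq C\tau$. So (ii) follows from the weak Harnack inequality for supersolutions \cite[Theorem 8.18]{GT01}, applied along chains of balls. Finally, (ii) at $\gamma g$ with $E=g^{-1}\overline U$ gives $a_\zeta(\gamma)\vol(U)\leq C_E(a_\zeta(\gamma g)+\tau)$, which is (iii).
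\end{proof}

We need the following special case of Demailly's $L^2$ existence theorem for singular weights.

\begin{theorem}[{\cite[Th\'eor\`eme 5.1]{Dem82}}]\label{thm:dbar}
Let $L$ be a Hermitian holomorphic line bundle on a complete K\"ahler $n$-fold. Let $\varphi$ be a bounded function, locally the sum of a plurisubharmonic function and a smooth function. Assume that
\[
i\Theta(L)+\hess\varphi\geq\lambda\, i\alpha\wedge\bar\alpha
\]
as currents, where $\lambda>0$ is a constant and $\alpha$ is a square integrable $(1,0)$-form. Let $s$ be a bounded measurable $L$-valued $(n,0)$-form in $L^2$ such that $\bar\alpha\wedge s$ is $\db$-closed. Then there is $v$ with
\[
\db v=\bar\alpha\wedge s,\qquad \int|v|^2e^{-\varphi}\leq\frac1\lambda\int|s|^2e^{-\varphi}.
\]
\end{theorem}

The main result of this section says that one step of the random walk with law $\mu_t$ rarely lowers the depth by more than a power of $\log(1/t)$.

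\begin{theorem}\label{thm:local}
There is a function $\varepsilon(t)$, tending to $0$ as $t\to0$, with the following property. If $t>0$ is small and $\zeta$ is a $t^3$-admissible function with $a_\zeta(1)\geq t$, then
\[
\mu_t\Big\{\gamma\in\Gamma : a_\zeta(\gamma)<\frac{a_\zeta(1)}{\log^4(1/t)}\Big\}\leq\varepsilon(t).
\]
\end{theorem}

\begin{proof}
Put
\[
\tau=t^3,\qquad \ell=\log(1/t),\qquad \lambda=\log\ell,\qquad b=a_\zeta(1)/\ell^3 .
\]
Then $\tau/b\leq t^2\ell^3$. We must bound $\mu_t(\Gamma')$, where $\Gamma'=\{\gamma: a_\zeta(\gamma)<b/\ell\}$. All estimates below are uniform in $\zeta$.

In Steps 1--3 we fix $y\in D$ with $B_t(y)\geq t^{n+1}$. After choosing a unit vector in the fibre at $y$, we set $\sigma=k_t(\cdot,y)/\sqrt{B_t(y)}\in H_t$. This section is bounded, and
\[
\|\sigma\|=1,\qquad |\sigma(y)|^2=B_t(y).
\]

\medskip\noindent\textbf{Step 1.} We cut $\sigma$ off to the region where $\zeta$ is large, and make it holomorphic again. Define
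\[
\eta=\frac1\lambda\log\Big(1+\frac\zeta b\Big),\qquad \kappa=\min(\eta,1),\qquad \varphi=-\eta-\frac{\zeta}{b\ell}.
\]
Bounded plurisubharmonic functions lie in $W^{1,2}_{\rm loc}$. So these three functions are bounded, compactly supported and in $W^{1,2}$. The chain rule and the inequality $\hess\zeta\leq\tau\theta$ give, for small $t$,
\[
t\theta+\hess\varphi\geq\Big(t-\frac\tau{\lambda b}-\frac\tau{b\ell}\Big)\theta+\lambda\, i\partial\eta\wedge\db\eta\geq\lambda\, i\partial\eta\wedge\db\eta .
\]
We have $\varphi\leq0$ everywhere. On $\{\eta<1\}$ we have $\zeta<b\ell$, and so $\varphi>-2$. On $U$ we have $\zeta\geq b\ell^3$, and so
\begin{equation}\label{eq:onU}
\kappa=1\quad\text{and}\quad\varphi\leq-\ell^2\qquad\text{on }U .
\end{equation}
Apply Theorem~\ref{thm:dbar} with $\alpha=\partial\eta$ and $s=\mathbf 1_{\{\eta<1\}}\sigma$, for which $\bar\alpha\wedge s=\db(\kappa\sigma)$. We obtain $v$ such that
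\begin{equation}\label{eq:v}
\kappa\sigma-v\in H_t,\qquad \|v\|^2\leq\int_{\hX}|v|^2e^{-\varphi}\leq\frac8\lambda .
\end{equation}

\medskip\noindent\textbf{Step 2.} We show that $\sigma$ has little mass on $\{\zeta<b\}$. By \eqref{eq:onU}, $v$ is holomorphic on $U$. Lemma~\ref{lem:local}(i), \eqref{eq:onU} and \eqref{eq:v} give, for small $t$,
\[
|v(y)|^2\leq C\int_U|v|^2\leq C\exp(-\ell^2)\leq t^{n+2}\leq tB_t(y).
\]
Thus $|(\kappa\sigma-v)(y)|\geq(1-\sqrt t)\sqrt{B_t(y)}$. By the extremal property of $B_t(y)$, this forces $\|\kappa\sigma-v\|\geq1-\sqrt t$. Therefore $\|\kappa\sigma\|\geq1-\sqrt t-\sqrt{8/\lambda}$. On $\{\zeta<b\}$ we have $\kappa\leq(\log2)/\lambda\leq1/2$. It follows that
\begin{equation}\label{eq:shallow}
\int_{\{\zeta<b\}}|\sigma|^2\leq\frac43\big(1-\|\kappa\sigma\|^2\big)\leq\frac C{\sqrt\lambda}.
\end{equation}

\medskip\noindent\textbf{Step 3.} We pass from values of $\zeta$ to depths. Let $\gamma\in\Gamma'$. By Lemma~\ref{lem:local}(ii) and Markov's inequality,
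\[
\vol\big(\gamma D\cap\{\zeta\geq b\}\big)\leq C\,\frac{a_\zeta(\gamma)+\tau}b\leq\frac C\ell .
\]
Lemma~\ref{lem:local}(i) then gives
\[
\int_{\gamma D\cap\{\zeta\geq b\}}|\sigma|^2\leq\frac C\ell\int_{\gamma U}|\sigma|^2 .
\]
The sets $\gamma U$ cover $\hX$ with bounded multiplicity. Summing over $\Gamma'$ and adding \eqref{eq:shallow}, we obtain
\begin{equation}\label{eq:sites}
\int_{\Gamma'D}|k_t(x,y)|^2\,dx=B_t(y)\int_{\Gamma'D}|\sigma|^2\leq\frac C{\sqrt\lambda}\,B_t(y).
\end{equation}

\medskip\noindent\textbf{Step 4.} We integrate over $y\in D$. If $B_t(y)<t^{n+1}$, then the left side of \eqref{eq:sites} is less than $t^{n+1}$ by \eqref{eq:kernel}. Hence, by \eqref{eq:mu} and Lemma~\ref{lem:index},
\[
\mu_t(\Gamma')\leq\frac C{\sqrt\lambda}+\frac{t^{n+1}\vol(D)}{P(t)}\leq\frac C{\sqrt\lambda}+Ct .
\]
We take the right side as $\varepsilon(t)$.
\end{proof}

\section{Constructing admissible functions via envelopes}\label{sec:envelope}

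A radial cutoff gives a $\tau$-admissible function supported in a ball of radius $C/\tau$. The volume of this ball may be exponential in $1/\tau$. The optimal admissible function has a much smaller support.

\begin{proposition}\label{prop:well}
For every $0<\tau\leq1$ there is a $\tau$-admissible function $\zeta$ such that
\[
a_\zeta(1)=1,\qquad \#\{\gamma\in\Gamma: a_\zeta(\gamma)>0\}\leq C\tau^{-n}.
\]
\end{proposition}

\begin{proof}
Fix a compactly supported continuous function $h:\hX\to[-1,0]$ with $h=-1$ on $U$. Let
\[
w=\sup\{u : u\text{ is $\tau\theta$-psh on }\hX,\ u\leq h\}.
\]
Since $h$ is continuous, the upper semicontinuous regularization of $w$ is a competitor. So $w$ is $\tau\theta$-psh. The constant $-1$ is also a competitor. Thus $-1\leq w\leq0$, and $w=-1$ on $U$.

\begin{claim}
The function $w$ has compact support.
\end{claim}

\begin{proof}
Choose a smooth compactly supported function $\psi\geq0$ on $\tY$ whose $\pi_1(Y)$-translates sum to $1$. Put $r(x)=\sum_{g\in\pi_1(Y)}|g|\,\psi(g^{-1}x)$, where $|g|$ is a word length. Then $r$ is a smooth exhaustion, and $dr$ and $\hess r$ are bounded with respect to $\omega$.

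Let $q:\mathbb R\to[-1,0]$ be smooth, equal to $-1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R\geq1$ we have $\hess\, q(r/R)\geq-(C/R)\,\omega$. For large $R$, the function $u=q(r/R)\circ\hat f$ is therefore $\tau\theta$-psh, and it equals $-1$ on $\supp h$. Hence $u\leq w\leq0$. Since $\hat f$ is proper, $u$ has compact support, and so does $w$.
\end{proof}

Let $\MA(w)=(\tau\theta+\hess w)^n$ be the Monge--Amp\`ere measure of Bedford and Taylor. We use three standard local facts, for which see \cite{BT82,GZ17}.
\begin{enumerate}[label=(\alph*)]
\item By balayage, $\MA(w)=0$ on the open set $\{w<h\}$.
\item Bounded $\tau\theta$-psh functions satisfy $\MA(\max(u,u'))\geq\mathbf 1_{\{u\geq u'\}}\MA(u)$. Taking $u=w$ and $u'=0$ gives $\mathbf 1_{\{w=0\}}\MA(w)\leq(\tau\theta)^n$.
\item By the Chern--Levine--Nirenberg inequality, $\int_{\supp h}\MA(w)\leq C$. The constant is independent of $\tau$, because $|w|\leq1$ and $\tau\leq1$.
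\end{enumerate}
By Stokes' formula, $\MA(w)$ and $(\tau\theta)^n$ have the same mass on any relatively compact open set containing $\supp w$. Note also that $w<h$ on $\{w<0\}\setminus\supp h$. Using (b), then (a), then (c), we get
\[
\tau^n\int_{\{w<0\}}\theta^n\leq\int_{\{w<0\}}\MA(w)\leq\int_{\supp h}\MA(w)\leq C .
\]
Set $\zeta=-w$. If $a_\zeta(\gamma)>0$, then $\gamma D\subset\{w<0\}$. The sets $\gamma D$ are disjoint, and each has $\theta^n$-mass $\int_X\theta^n>0$. This gives the required bound.
\end{proof}

\section{$L^2$-nonvanishing and polynomial concentration}\label{sec:group}

This section proves the main theorems. In \S\ref{sub:two} we combine the two preceding sections to show that $\chi(X,K_X)=0$ implies \PC. The rest is group theory. From \PC\ we extract measures $\rho$ with atoms at most $1/M$ such that, for every $s\in\Gamma$, the measure $\check\rho*\delta_s*\rho$ is essentially carried by $M^{1+\epsilon}$ points. Such measures behave like uniform measures on large finite normal subgroups. In \S\ref{sub:betti} we use them to push all cycles onto a sparse set of simplices, which kills the $L^2$-homology. In \S\ref{sub:acyl} we show, by counting triangles, that they cannot exist on an acylindrically hyperbolic group. These two subsections are independent of each other.

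\subsection{Two preliminary results}\label{sub:two}

\begin{proposition}\label{prop:PC}
In the setting of Theorem~\ref{main:B}, if $\chi(X,K_X)=0$, then $\Gamma$ has property \PC.
\end{proposition}

\begin{proof}
Let $t$ run through a sequence tending to $0$, and put $N_t=1/P(t)$. Since $P(0)=0$, we have $N_t\geq c/t$. By \eqref{eq:atom}, the atoms of $\mu_t$ are at most $1/N_t$. Let $\zeta$ be given by Proposition~\ref{prop:well} with $\tau=t^3$, and put $W_t=\{\gamma:a_\zeta(\gamma)>0\}$. For small $t$,
\[
|W_t|\leq Ct^{-3n}\leq N_t^{3n+1}.
\]

Fix $s_0,\dots,s_m\in\Gamma$, and let $g_1,\dots,g_m$ be independent with law $\mu_t$. We form the product $s_0g_1s_1\cdots g_ms_m$ from left to right, starting from $a_\zeta(1)=1$. Suppose that the current product $\gamma$ has depth $a\geq t$.

If the next factor is $s_j$, then by Lemma~\ref{lem:local}(iii) the new depth is at least $c_{s_j}a-t^3\geq c_{s_j}a/2$. If the next factor is $g_j$, we apply Theorem~\ref{thm:local} to $\zeta\circ\gamma$. The new depth is then at least $a/\log^4(1/t)$, with conditional probability at least $1-\varepsilon(t)$.

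As long as no step fails, the depth is at least $c\log^{-4m}(1/t)$, where $c$ depends only on the $s_j$. This exceeds $t$ when $t$ is small, so the argument applies at every step. Hence the full product lies in $W_t$ with probability at least $1-m\varepsilon(t)$.
\end{proof}

\begin{lemma}\label{lem:doubling}
Let $\Gamma$ have property \PC, and let $\epsilon>0$. There are finitely supported probability measures $\rho_i$ on $\Gamma$ and real numbers $M_i\to\infty$ such that
\begin{enumerate}
\item $\rho_i(\gamma)\leq1/M_i$ for all $\gamma\in\Gamma$;
\item for each $s\in\Gamma$ there are sets $V_i(s)$ with $|V_i(s)|\leq M_i^{1+\epsilon}$ and $(\check\rho_i*\delta_s*\rho_i)(V_i(s))\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a sequence of measures $\nu_i=\delta_{s_0}*\mu_i*\cdots*\mu_i*\delta_{s_m}$, with $m\geq1$ and the $s_j$ fixed, a \emph{word}. Say that $\alpha>0$ is \emph{attained} if some word satisfies
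\[
\limsup_{i\to\infty}\ \nu_i\{\gamma:\nu_i(\gamma)\leq N_i^{-\alpha}\}>0 .
\]
If $\alpha$ is attained, so is every smaller positive number. The word $\mu_i$ shows that $1$ is attained. No $\alpha>d$ is attained, because the mass in question is at most $N_i^{d-\alpha}+\nu_i(\Gamma\setminus W_i)$. So we can choose $0<\alpha<\alpha'<(1+\epsilon)\alpha$ such that $\alpha$ is attained, by a word $\nu_i$, and $\alpha'$ is not.

Along a subsequence, there are finite sets $A_i$ with $\nu_i(A_i)\geq c>0$ and $\nu_i\leq N_i^{-\alpha}$ on $A_i$. Let $\rho_i$ be the normalized restriction of $\nu_i$ to $A_i$, and let $M_i=cN_i^\alpha$. Then (i) holds.

Since $\mu_i$ is symmetric, $\nu_i'=\check\nu_i*\delta_s*\nu_i$ is again a word. Put $V_i(s)=\{\gamma:\nu_i'(\gamma)>N_i^{-\alpha'}\}$. After discarding finitely many $i$, independently of $s$, we have $|V_i(s)|\leq N_i^{\alpha'}\leq M_i^{1+\epsilon}$. As $\alpha'$ is not attained, $\nu_i'(\Gamma\setminus V_i(s))\to0$. Now (ii) follows from $\check\rho_i*\delta_s*\rho_i\leq c^{-2}\nu_i'$.
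\end{proof}

\subsection{Case of nonzero $L^2$-Betti numbers}\label{sub:betti}
For a finite symmetric set $F\subset\Gamma$ containing $1$, let $E_F$ be the complex whose $j$-simplices are the tuples $(g_0,\dots,g_j)\in\Gamma^{j+1}$ with $g_a^{-1}g_b\in F$ for all $a,b$. The group $\Gamma$ acts freely on the left, with at most $|F|^j$ orbits of $j$-simplices. The chain complexes of the $E_F$ exhaust the bar resolution. The $L^2$-Betti numbers of $\Gamma$ are given by
\begin{equation}\label{eq:betti}
b_j^{(2)}(\Gamma)=\sup_F\ \inf_{F'\supset F}\ \dim_\Gamma\overline{{\rm Im}}\big[H_j^{(2)}(E_F)\to H_j^{(2)}(E_{F'})\big];
\end{equation}
see \cite{CG86} and \cite[Chapter 6]{Luc02}.

\begin{theorem}\label{thm:acyclic}
Let $\Gamma$ have property \PC.
\begin{enumerate}
\item One has $b_j^{(2)}(\Gamma)=0$ for all $j$.
\item Assume that $\Gamma$ has a finite classifying complex, and let $(\Gamma_l)$ be a decreasing sequence of normal subgroups of finite index with trivial intersection. Then $\dim_\bF H_j(\Gamma_l,\bF)/[\Gamma:\Gamma_l]\to0$ for every field $\bF$ and every $j$.
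\end{enumerate}
\end{theorem}

\begin{proof}
Fix $j$ and $F$, and apply Lemma~\ref{lem:doubling} with $\epsilon=1/(2j+2)$. We drop the index $i$, and $o(1)$ refers to $i\to\infty$. Put
\[
p=M^{\epsilon-1},\qquad V=\{1\}\cup\bigcup_{s\in F}V(s).
\]
For a random set $\Sigma\subset\Gamma^{j+1}$ with $\Gamma$-invariant law, let $\dens(\Sigma)$ be the expected number of its elements with first entry $1$.

\medskip\noindent\textbf{Step 1.} We construct a random map $r:\Gamma\to\Gamma$. Let $(\xi_h)_{h\in\Gamma}$ be independent variables, equal to $1$ with probability $p$ and to $0$ otherwise. Put
\[
Z_g=\sum_{h\in\Gamma}\xi_h\,\rho(g^{-1}h).
\]
Call $g$ \emph{good} if $Z_g\geq p/2$. The variable $Z_g$ has mean $p$ and variance at most $p/M$. So $g$ is good with probability at least $1-4M^{-\epsilon}$.

Given $\xi$, choose the values $r(g)$ independently, as follows. If $g$ is good, let $r(g)=h$ with probability $\xi_h\rho(g^{-1}h)/Z_g$. Otherwise let $r(g)=g$. For each $\gamma\in\Gamma$, the map $g\mapsto\gamma r(\gamma^{-1}g)$ has the same law as $r$.

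For $g\neq g'$ and $h\neq h'$, the equality $\bE[\xi_h\xi_{h'}]=p^2$ gives
\[
\bP\big[g,g'\text{ good},\ r(g)=h,\ r(g')=h'\big]\leq4\,\rho(g^{-1}h)\,\rho(g'^{-1}h').
\]
Consequently, for $s\in F$,
\begin{equation}\label{eq:pair}
\bP\big[g,gs\text{ good},\ r(g)^{-1}r(gs)\notin V\big]\leq4\,(\check\rho*\delta_s*\rho)(\Gamma\setminus V)=o(1).
\end{equation}

\medskip\noindent\textbf{Step 2.} Let $\Sigma$ be the set of images under $r$ of the $j$-simplices of $E_F$. We show that $\dens(\Sigma)=o(1)$.

Call a simplex $(g_0,\dots,g_j)$ of $E_F$ \emph{regular} if all the $g_a$ are good and $r(g_0)^{-1}r(g_a)\in V$ for all $a$. By Step 1 and \eqref{eq:pair}, the irregular simplices have density $o(1)$. By invariance, the expected number of irregular simplices with $r(g_0)=1$ equals the expected number with $g_0=1$. So their images also have density $o(1)$.

The image of a regular simplex has the form $(h,hv_1,\dots,hv_j)$, where $v_a\in V$ and $\xi=1$ at every entry. To bound the density of such tuples, take $h=1$ and sum over $v_1,\dots,v_j$ in turn. Each $v_a$ either repeats one of at most $j$ earlier entries, or is new and contributes a factor $p$. The density is therefore at most
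\[
p\,(j+p|V|)^j=O\big(M^{(2j+1)\epsilon-1}\big)=o(1).
\]

\medskip\noindent\textbf{Step 3.} We prove (i). Let $S=\{1\}\cup\supp\rho$ and $F'=S^{-1}FS$. Since $r(g)\in gS$, the map $r$ sends $E_F$ to $E_{F'}$. The prism operator
\[
(g_0,\dots,g_k)\longmapsto\sum_{a=0}^k(-1)^a\big(g_0,\dots,g_a,r(g_a),\dots,r(g_k)\big)
\]
is a chain homotopy in $E_{F'}$ between the inclusion and $r_*$. As $S$ is finite, both $r_*$ and this homotopy are bounded on $\ell^2$-chains. So every $\ell^2$-cycle of $E_F$ of degree $j$ is homologous in $E_{F'}$ to an $\ell^2$-cycle supported on $\Sigma$.

Identify the closed image in \eqref{eq:betti} with a $\Gamma$-invariant space $\mathcal V$ of harmonic $j$-chains of $E_{F'}$. Let $Q$ be the orthogonal projection onto $\mathcal V$. By the previous paragraph, $Q\mathbf 1_\Sigma$ has dense range in $\mathcal V$ for every outcome. The partial isometry $J$ in its polar decomposition thus satisfies
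\[
JJ^*=Q,\qquad J^*J\leq\mathbf 1_\Sigma .
\]
For $j$-simplices $x,y$ of $E_{F'}$, put $m(x,y)=\bE\,|\langle Jx,y\rangle|^2$. This function is invariant under the diagonal action of $\Gamma$. Let $\mathcal R$ be the set of $j$-simplices of $E_{F'}$ with first entry $1$. Then
\[
\dim_\Gamma\mathcal V=\sum_{y\in\mathcal R}\langle Qy,y\rangle=\sum_{y\in\mathcal R}\sum_xm(x,y)=\sum_{x\in\mathcal R}\sum_ym(x,y)\leq\sum_{x\in\mathcal R}\bP[x\in\Sigma]=\dens(\Sigma).
\]
By Step 2, the infimum over $F'$ in \eqref{eq:betti} is zero. This proves (i).

\medskip\noindent\textbf{Step 4.} We prove (ii). There is a chain homotopy equivalence from a finite free $\bZ\Gamma$-resolution of $\bZ$ to the bar resolution. Choose $F$ so that its image consists of chains of $E_F$. Then $H_j(\Gamma_l\backslash E_F,\bF)\to H_j(\Gamma_l,\bF)$ is onto for every $l$.

Fix $i$, and repeat Step 1 with all random choices made $\Gamma_l$-periodically, independently on distinct cosets. This gives a $\Gamma_l$-equivariant map $r_l$, with image set $\Sigma_l$. By the prism homotopy, every class in $H_j(\Gamma_l,\bF)$ is represented by a cycle supported on $\Gamma_l\backslash\Sigma_l$. Hence
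\[
\dim_\bF H_j(\Gamma_l,\bF)\leq\bE\,|\Gamma_l\backslash\Sigma_l|=[\Gamma:\Gamma_l]\,\dens(\Sigma_l).
\]
The set $\Sigma\cap\mathcal R$ depends only on the random choices made in a fixed finite subset of $\Gamma$. For large $l$ this subset injects into $\Gamma/\Gamma_l$, and then $\dens(\Sigma_l)=\dens(\Sigma)$. We let $l\to\infty$ and then $i\to\infty$.
\end{proof}

\subsection{Case of acylindrically hyperbolic groups}\label{sub:acyl}
An isometric action of $\Gamma$ on a metric space is \emph{acylindrical} if for every $R$ there are $R'$ and $N$ such that
\[
d(x,y)\geq R'\quad\Longrightarrow\quad\#\{\gamma: d(x,\gamma x)\leq R,\ d(y,\gamma y)\leq R\}\leq N .
\]
The group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a geodesic Gromov hyperbolic space. It then contains infinitely many loxodromic elements with pairwise disjoint pairs of fixed points at infinity \cite[Theorem 1.1]{Osi16}.

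\begin{theorem}\label{thm:acyl}
An acylindrically hyperbolic group does not have property \PC.
\end{theorem}

\begin{proof}
Fix an action as above and a base point $o$. We write $(x|y)_z=\frac12(d(z,x)+d(z,y)-d(x,y))$. Let $\delta$ be a hyperbolicity constant, so that
\begin{equation}\label{eq:hyp}
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta
\end{equation}
for all $x,y,z,w$. Choose loxodromic elements $h_1,\dots,h_6$ with pairwise disjoint pairs of fixed points. There is $C_0$ such that $(h_a^mo\,|\,h_b^{m'}o)_o\leq C_0$ for all $a\neq b$ and $m,m'\in\bZ$. Put
\[
C_1=C_0+2\delta,\qquad R_1=5C_1+2\delta,\qquad R=3R_1+2C_1+2\delta .
\]
Let $R'$ and $N$ be the acylindricity constants for $R$. Fix $q$ such that $d(o,h_a^qo)>\max(R',2C_1)$ for all $a$.

Suppose that $\Gamma$ has \PC, and apply Lemma~\ref{lem:doubling} with $\epsilon=1/4$. Let $k\in\{1,2,3\}$. By \eqref{eq:hyp}, each $g\in\Gamma$ satisfies $(go\,|\,s^{-1}o)_o\leq C_1$ for at least one $s\in\{h_{2k-1}^q,h_{2k}^q\}$. After passing to a subsequence, we can therefore fix $s_k$ in this pair such that
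\[
A_k=\{g\in\Gamma:(go\,|\,s_k^{-1}o)_o\leq C_1\}
\]
has $\rho_i(A_k)\geq1/2$ for all $i$. Set $T=s_1A_1\times s_2A_2\times s_3A_3$.

\begin{claim}\label{claim:center}
Each orbit of the diagonal left action of $\Gamma$ on $\Gamma^3$ meets $T$ in at most $N$ points.
\end{claim}

\begin{proof}
Let $(g_1,g_2,g_3)\in T$, and put $x_k=g_ko$. The definition of $A_k$ gives $(o|x_k)_{s_ko}\leq C_1$, that is,
\begin{equation}\label{eq:shadow}
(x_k|s_ko)_o\geq d(o,s_ko)-C_1>C_1 .
\end{equation}
For $k\neq l$ we have $(s_ko|s_lo)_o\leq C_0$. Applying \eqref{eq:hyp} twice, we get
\begin{equation}\label{eq:center}
(x_k|x_l)_o\leq C_1\qquad(k\neq l).
\end{equation}
Suppose that $\gamma^{-1}(g_1,g_2,g_3)\in T$ as well, and put $o'=\gamma o$. Then \eqref{eq:shadow} and \eqref{eq:center} also hold with $o'$ and $\gamma s_ko$ in place of $o$ and $s_ko$.

We first bound $d(o,o')$. For $\{k,l,m\}=\{1,2,3\}$ and any point $z$,
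\[
d(z,x_k)=(x_l|x_m)_{x_k}+(x_k|x_l)_z+(x_k|x_m)_z-(x_l|x_m)_z .
\]
So $|d(o,x_k)-d(o',x_k)|\leq3C_1$ for all $k$. By \eqref{eq:hyp} and \eqref{eq:center}, some $k$ satisfies $(x_k|o')_o\leq C_1+\delta$. For this $k$,
\[
d(o,o')=2(x_k|o')_o+d(o',x_k)-d(o,x_k)\leq R_1 .
\]

Now put $y=s_1o$, $y'=\gamma y$ and $d_1=d(o,y)$. By \eqref{eq:shadow}, we have $(x_1|y)_o\geq d_1-C_1$ and $(x_1|y')_o\geq d_1-C_1-R_1$. Hence $(y|y')_o\geq d_1-C_1-R_1-\delta$. Since $d(o,y')\leq d_1+R_1$, it follows that
\[
d(y,y')=d_1+d(o,y')-2(y|y')_o\leq R .
\]
Thus $\gamma$ moves both $o$ and $y$ by at most $R$, while $d(o,y)\geq R'$. There are at most $N$ such $\gamma$.
\end{proof}

Let $u_1,u_2,u_3$ be independent with law $\rho_i$, and put $g_k=s_ku_k$. The triple $(g_1,g_2,g_3)$ lies in $T$ with probability at least $1/8$. With probability $1-o(1)$ we have $g_1^{-1}g_k\in V_i(s_1^{-1}s_k)$ for $k=2,3$. This condition confines the triple to at most $M_i^{5/2}$ orbits. Each individual triple has probability at most $M_i^{-3}$. By Claim~\ref{claim:center},
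\[
\frac18-o(1)\leq N\,M_i^{5/2}M_i^{-3}.
\]
This is impossible, since $M_i\to\infty$.
\end{proof}

\subsection{Proofs of Theorems~\ref{main:A} and~\ref{main:B}}

\begin{proof}[Proof of Theorem~\ref{main:B}]
Part (i) follows from Lemma~\ref{lem:index} and Proposition~\ref{prop:PC}. Under either hypothesis of (ii), $\Gamma$ does not have \PC, by Theorem~\ref{thm:acyclic}(i) or Theorem~\ref{thm:acyl}. So $\chi(X,K_X)>0$ by (i). The last assertion of Lemma~\ref{lem:index} provides a nonzero $L^2$ holomorphic $n$-form on $\hX$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:A}]
We apply the preceding results to the identity map of $X$, so that $\Gamma=\pi_1(X)$ and $\hX=\tX$. Lemma~\ref{lem:index} gives $\chi(X,K_X)\geq0$ and (i)$\Rightarrow$(ii).

Since $\tX$ is contractible, $b_j^{(2)}(\Gamma)$ is the $j$-th $L^2$-Betti number of $\tX$. This is the $\Gamma$-dimension of the space of $L^2$ harmonic $j$-forms \cite[Chapters 1 and 6]{Luc02}. An $L^2$ holomorphic $n$-form is harmonic, so (ii)$\Rightarrow$(iii). Theorem~\ref{thm:acyclic}(i) gives (iii)$\Rightarrow$(iv), and Theorem~\ref{main:B}(i) gives (iv)$\Rightarrow$(i).

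If $\Gamma$ is acylindrically hyperbolic, then (iv) holds by Theorem~\ref{thm:acyl}. Suppose instead that $\chi(X,\Omega_X^p)\neq0$. By Atiyah's index theorem \cite{Ati76},
\[
\chi(X,\Omega^p_X)=\sum_q(-1)^q\dim_\Gamma H^{p,q}_{(2)}(\tX).
\]
So $\tX$ has a nonzero $L^2$ harmonic $(p,q)$-form for some $q$, and (iii) holds. The topological Euler characteristic and the signature are linear combinations of the numbers $\chi(X,\Omega_X^p)$, so these cases are included.

Finally, if the conditions fail, then $\Gamma$ has \PC, and the assertion on homology growth is Theorem~\ref{thm:acyclic}(ii).
\end{proof}

\end{document}
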